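\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\def\d{\delta}
\def\D{\mathbb D}
\def\B{\mathbb B}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\LL{\mathcal L}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title[Negatively pinched K\"ahler metrics]
{Negatively pinched K\"ahler metrics on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded pseudoconvex domain of finite type in $\C^2$ carries a complete
K\"ahler metric whose holomorphic bisectional curvature lies between two negative constants.
This settles, in dimension two, the existence part of a conjecture of Bracci, Gaussier and Zimmer.
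The result extends to Levi corank at most one in $\C^n$, and this bound on the corank is optimal.
Such a metric also exists on every Gromov hyperbolic pseudoconvex domain with $\mathcal C^1$-smooth
boundary whose Carath\'eodory, Bergman and Kobayashi metrics are comparable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations.}

A bounded plane domain has a complete metric of constant negative curvature, which governs much of
its function theory. In several variables its place is taken by the Kobayashi metric. This is only a
Finsler metric, usually not smooth, so its negative curvature is mostly expressed in coarse terms.
For instance, it is Gromov hyperbolic on strongly pseudoconvex domains \cite{BB} and on pseudoconvex
domains of finite type in $\C^2$ \cite{Fi}. One would like to know when this coarse property
reflects the presence of a negatively curved K\"ahler metric.

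The holomorphic sectional curvature is too weak for this purpose, since it is negatively pinched on
the bidisc. On the other hand, by a theorem of Yang \cite{Ya}, no complete K\"ahler metric on the
bidisc has negatively pinched holomorphic \emph{bisectional} curvature.

Bracci, Gaussier and Zimmer \cite[Section 1]{BGZ} conjectured that a smooth bounded pseudoconvex
domain has a complete K\"ahler metric with negatively pinched holomorphic bisectional curvature near
the boundary if and only if it is of finite type. They proved the ``only if'' part for convex domains.
The problem is restated for $\C^2$ in \cite{BG}, where an obstruction to existence in dimension three
is also pointed out.

\subsection{Overview.}

We prove the existence part of the conjecture in $\C^2$, and for Levi corank at most one in any
dimension (Theorem \ref{main}). We also show that, on a large class of domains with
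$\mathcal C^1$-smooth boundary, Gromov hyperbolicity can be upgraded to pinched negative bisectional
curvature (Theorem \ref{gromov}). The ``only if'' part of the conjecture is not treated here.

We use normal lifts, as does the method of Nikolov and Thomas \cite[Section 4]{NT}, which has a precursor in
\cite{BB}. To estimate the distance between two points, they lift both along the inner normal up to a
height where the points become neighbors, and they control the lifts by elementary comparisons.
We lift whole balls, and then a K\"ahler potential $u$ of a metric comparable to the Kobayashi metric.
If the translation along the normal $\nu$ is contracting, then the difference of two lifts,
\[
u(z+t\nu)-u(z+Mt\nu),
\]
is bounded, and it is strongly plurisubharmonic on the layer of thickness $t$ along the boundary.
A high exponential of this difference has negative curvature there. Summing over dyadic values of $t$
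produces the metric. No supporting hypersurfaces or off-diagonal kernel estimates near the boundary
are needed.

Bounded plurisubharmonic weights attached to boundary layers go back to Catlin \cite{Ca1,Ca2}.
Zimmer \cite{Z2} derived subelliptic estimates from Gromov hyperbolicity on convex domains, in a spirit
close to that of Section \ref{pfgromov}. The strict contraction argument in that section is modeled on
the Earle--Hamilton theorem \cite{EH}.

\subsection{Definitions and notations.}

The relation $a\lesssim b$ stands for $a\le Cb$ with a constant $C$ independent of the variables, and
$a\asymp b$ stands for $a\lesssim b\lesssim a$. The value of $C$ may change from one formula to the
next. The unit disc and the unit ball of $\C^n$ are $\D$ and $\B$, and $|X|$ is the Euclidean norm.

Domains are always bounded. We write $\d_D(z)$ for the distance from $z$ to $\partial D$, and $n_p$
for the inner unit normal at $p\in\partial D$. Finite type is meant in the sense of D'Angelo, and
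includes the $\mathcal C^\infty$-smoothness of $\partial D$. A pseudoconvex domain has \emph{Levi
corank at most one} if its Levi form has at least $n-2$ positive eigenvalues at each boundary point.
This is automatic when $n=2$.

For a smooth real function $\Phi$, put $\LL\Phi(z;X)=\sum\Phi_{i\bar j}(z)X_i\overline X_j$.
If $\LL\Phi$ is positive definite, it is a K\"ahler metric with curvature tensor
\begin{equation}\label{curv}
\mathcal R_{i\bar jk\bar l}=-\Phi_{i\bar jk\bar l}
+\sum_{r,s}\Phi^{r\bar s}\Phi_{ik\bar s}\Phi_{r\bar j\bar l}.
\end{equation}

\begin{definition}
A K\"ahler metric is \emph{negatively pinched} if there are constants $0<a\le b$ such that
$-b\le\mathcal R(X,\overline X,Y,\overline Y)\le-a$ for all its unit vectors $X,Y$ at all points.
\end{definition}

\subsection{Invariant quantities.}

The Kobayashi--Royden and Carath\'eodory--Reiffen metrics of $D$ are
\begin{gather*}
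\kappa_D(z;X)=\inf\{|\alpha|: f\in\mathcal O(\D,D),\ f(0)=z,\ \alpha f'(0)=X\},\\
\gamma_D(z;X)=\sup\{|F'(z)X|: F\in\mathcal O(D,\D),\ F(z)=0\}.
\end{gather*}
The Kobayashi distance $k_D$ is obtained by integrating $\kappa_D$. Let $K_D(z,w)$ be the Bergman kernel
and $K_D(z)=K_D(z,z)$. The Bergman metric $\beta_D$ is defined by $\beta_D^2=\LL\log K_D$.
It is complete when $D$ is pseudoconvex with $\mathcal C^1$-smooth boundary \cite{Oh}.

For Gromov hyperbolic spaces we refer to \cite[Chapter III.H]{BH}. We shall use that hyperbolicity of
geodesic spaces is invariant under bi-Lipschitz maps, that geodesic quadrilaterals in such spaces are
uniformly thin, and the Morse lemma on the stability of quasi-geodesics.

\subsection{Previous results.}

Near the boundary of a strongly pseudoconvex domain, the Bergman metric is negatively pinched
\cite{Kl,KY}. Bland \cite{Bl} proved negative pinching for the K\"ahler--Einstein metric of the Thullen
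domains. On Reinhardt domains of finite type in $\C^2$, the holomorphic sectional curvature of the
Bergman metric is negatively pinched near the boundary \cite{Fu}. Bakkacha \cite{Bak} showed that if a
bounded domain has a complete K\"ahler metric which is negatively pinched near the boundary, then it has
one which is negatively pinched everywhere.

Broder and Gaussier \cite[Theorem 2.2]{BrG} recently constructed complete K\"ahler metrics with
bisectional curvature at most $-1$ on pseudoconvex domains in $\C^2$ with real-analytic boundary.
Their theorem gives no lower bound on the curvature, and it applies to products as well.

We rely on two known results. The first is due to Catlin \cite[Theorem 1]{Ca2} for $n=2$, and to Cho
\cite[Theorem 1]{Cho} in general.

\begin{prop}\label{catlin}
Let $D\subset\C^n$ be a pseudoconvex domain of finite type and Levi corank at most one, and let
$p\in\partial D$. Near $p$ there are a smooth frame $L_1,\dots,L_n$ of $(1,0)$-vector fields and
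nonnegative Lipschitz functions $C_2,\dots,C_m$, not all vanishing at $p$, such that for $z\in D$ near
$p$ and $X=\sum b_jL_j(z)$, each of $\gamma_D(z;X)$, $\beta_D(z;X)$, $\kappa_D(z;X)$ is comparable to
\begin{equation}\label{cat}
|b_1|\sum_{l=2}^m\left(\frac{C_l(z)}{\d_D(z)}\right)^{1/l}
+\sum_{j=2}^{n-1}\frac{|b_j|}{\sqrt{\d_D(z)}}+\frac{|b_n|}{\d_D(z)}.
\end{equation}
\end{prop}

Part (a) of the next statement combines Shi's smoothing by the K\"ahler--Ricci flow \cite{Shi} with
\cite[Theorem 9]{WY}. Part (b) is \cite[Theorem 2]{WY}.

\begin{prop}\label{wy}
Let $g$ be a complete K\"ahler metric on $D$ with bounded holomorphic sectional curvature.
\begin{enumerate}[(a)]
\item There are holomorphic maps $\Psi_z:\B\to D$, $z\in D$, such that $\Psi_z(0)=z$ and $\Psi_z^*g$ is
comparable to the Euclidean metric, uniformly in $z$.
\item If the holomorphic sectional curvature is bounded above by a negative constant, then $g$ is
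comparable to $\kappa_D^2$.
\end{enumerate}
\end{prop}

\section{Results}

Our main result is the following.

\begin{thm}\label{main}
Let $D$ be a pseudoconvex domain of finite type in $\C^2$ or, more generally, a pseudoconvex domain of
finite type and Levi corank at most one in $\C^n$. Then $D$ carries a complete, negatively pinched
K\"ahler metric.
\end{thm}

The pinching holds on the whole of $D$. The statement fails for Levi corank two, see Proposition
\ref{corank}. In Section \ref{pfmain} we deduce Theorem \ref{main} from a general criterion.

\begin{definition}
A domain $D$ with $\mathcal C^1$-smooth boundary has \emph{contracting lifts} if for each
$p\in\partial D$ there are $\eps,t_0,C>0$ and a neighborhood $V$ of $p$ such that
\begin{equation}\label{contr}
\kappa_D(z+tn_p;X)\le C\left(1+\frac{t}{\d_D(z)}\right)^{-\eps}\kappa_D(z;X)
\end{equation}
for all $z\in D\cap V$, $0\le t\le t_0$ and $X\in\C^n$.
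\end{definition}

\begin{thm}\label{crit}
Let $D$ be a pseudoconvex domain with $\mathcal C^1$-smooth boundary and contracting lifts, such that
$\beta_D\asymp\kappa_D$. Then there is $\Phi\in\mathcal C^\infty(D)$ such that $\LL\Phi\asymp\kappa_D^2$
and $\LL\Phi$ is a complete, negatively pinched K\"ahler metric.
\end{thm}

The proof occupies Section \ref{pfcrit}. In Section \ref{pfgromov} we obtain \eqref{contr} from coarse
geometry alone, which leads to the next theorem.

\begin{thm}\label{gromov}
Let $D$ be a pseudoconvex domain with $\mathcal C^1$-smooth boundary such that
$\gamma_D\asymp\beta_D\asymp\kappa_D$. If $(D,k_D)$ is Gromov hyperbolic, then $D$ has contracting lifts,
and hence carries a complete, negatively pinched K\"ahler metric.
\end{thm}

The three metrics are comparable on domains with the uniform squeezing property \cite{Ye} and on
$\C$-convex domains \cite{NPZ}. So, for such domains with $\mathcal C^1$-smooth boundary, Gromov
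hyperbolicity is the only hypothesis left. Together with \cite{Ca2} and \cite{Fi}, Theorem \ref{gromov}
also gives a second proof of Theorem \ref{main} in $\C^2$.

\section{Proof of Theorem \ref{main}}
\label{pfmain}

Proposition \ref{catlin} and the compactness of $\partial D$ give $\beta_D\asymp\kappa_D$. By Theorem
\ref{crit}, it suffices to check \eqref{contr}.

Let $z'=z+tn_p$ and $\lambda=1+t/\d_D(z)$, so that $\d_D(z')\asymp\d_D(z)+t=\lambda\d_D(z)$.
When we pass from $z$ to $z'$, the coordinates $b_j$ of $X$ change by $O(t|X|)$. Their coefficients in
\eqref{cat} at $z'$ are $O(1/t)$, so these changes contribute $O(|X|)$. Since
$C_l(z')\le C_l(z)+O(t)$, we also have
\[
\left(\frac{C_l(z')}{\d_D(z')}\right)^{1/l}
\lesssim\lambda^{-1/m}\left(\frac{C_l(z)}{\d_D(z)}\right)^{1/l}+1.
\]
Therefore $\kappa_D(z';X)\lesssim\lambda^{-1/m}\kappa_D(z;X)+|X|$. As some $C_l(p)$ is positive,
\eqref{cat} yields
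\[
|X|\lesssim\d_D(z)^{1/m}\kappa_D(z;X)\lesssim\lambda^{-1/m}\kappa_D(z;X).
\]
Thus \eqref{contr} holds with $\eps=1/m$.\qed

\section{Proof of Theorem \ref{crit}}
\label{pfcrit}

Throughout this section and the next, $D$ is pseudoconvex with $\mathcal C^1$-smooth boundary, and
$\beta_D\asymp\kappa_D$. Condition \eqref{contr} will not be used before subsection \ref{potential}.

We write $K=K_D$, $g=\LL\log K$ and $|X|_z=\beta_D(z;X)$. The Bergman distance is denoted by $d$, and
its open balls by $B(z,R)$. The elementary bounds for $\kappa_D$ give
\begin{equation}\label{triv}
|X|\lesssim|X|_z\lesssim|X|/\d_D(z).
\end{equation}
For a holomorphic map $f$ from a Euclidean ball to $D$, let $\|f'\|$ be the supremum of
$|f'(\zeta)X|_{f(\zeta)}$ over all $\zeta$ and all $X$ with $|X|=1$.

\subsection{Charts.}

The facts in this subsection are of a familiar kind, compare \cite{Z1}.

\begin{prop}\label{charts}
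There are holomorphic maps $\Psi_z:\B\to D$ with $\Psi_z(0)=z$ such that, uniformly in $z\in D$:
\begin{enumerate}[(a)]
\item $\Psi_z^*g$ is comparable to the Euclidean metric;
\item the derivatives of any given order of the coefficients of $\Psi_z^*g$ are bounded;
\item if $f:r\B\to D$ is holomorphic, $f(0)=z$ and $\|f'\|\le A$, then $f=\Psi_z\circ\tilde f$ on a ball
$r'\B$, where $r'$ depends only on $r$ and $A$, $\tilde f(0)=0$, and $|\tilde f'|\lesssim\|f'\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a holomorphic map into $D$ from a ball of radius $r$ about the origin, of any dimension at
most $n$, with $\|f'\|\le A$. Since $g$ is induced by a Fubini--Study metric \cite{Ko},
\[
\arccos\frac{|K(z,w)|}{\sqrt{K(z)K(w)}}\le d(z,w).
\]
Following Calabi \cite{Cal}, consider
\[
\tilde K(x,y)=\frac{K(f(x),f(y))\,K(f(0))}{K(f(x),f(0))\,K(f(0),f(y))}.
\]
On a ball whose radius depends only on $r$ and $A$, this function is holomorphic in $(x,\bar y)$ and
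$1\le\tilde K(x,x)\le2$. Hence $|\tilde K|\le2$ there, by the Cauchy--Schwarz inequality. As
$f^*g=\LL\log\tilde K(x,x)$, the Cauchy estimates bound all derivatives of $f^*g$ at $0$ in terms of $r$,
$A$ and the order.

Now let $|X|_z=1$. Because $\beta_D\asymp\kappa_D$, there is a disc $f:\frac12\D\to D$ with $f(0)=z$,
$f'(0)=cX$, $c\gtrsim1$ and $\|f'\|\lesssim1$. By the above, the curvature of $f^*g$ at $0$ is bounded.
By the Gauss equation, the holomorphic sectional curvature of $g$ is bounded below. It is always at most
$2$ \cite{Ko}. So Proposition \ref{wy}(a) provides maps satisfying (a). The first paragraph gives (b) on
$\frac12\B$, and we rescale.

By (a), $\Psi_z$ is a local biholomorphism, and every sufficiently short curve starting at $z$ lifts to
a curve in $\frac12\B$ starting at $0$. Lifting the images of the radii under $f$, we get (c).
\end{proof}

The Ricci curvature of $g$ is bounded by (a) and (b). Hence, for a large constant $N$, the function
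\[
u=N\log K+\log\det(g_{i\bar j})
\]
satisfies
\begin{equation}\label{levi}
\LL u(z;X)\asymp|X|_z^2.
\end{equation}
Moreover, by (b), the coefficients of $\LL(u\circ\Psi_z)$ have uniformly bounded derivatives of each order.

\subsection{Lifts along the normal.}
\label{lifts}

Fix $p\in\partial D$ and put $\nu=n_p$. The words ``near $p$'' and ``small'' refer to a neighborhood and
to a bound which may be reduced finitely many times.

In suitable unitary coordinates, $\nu=(0,\dots,0,1)$ and $D$ is defined near $p$ by $h>0$, where
\[
h(z)=\Re z_n-\varphi(z_1,\dots,z_{n-1},\Im z_n)
\]
and $\varphi$ is a $\mathcal C^1$ function whose differential vanishes at $p$. Thus $h\asymp\d_D$ and
$h(z+t\nu)=h(z)+t$ for real $t$.

Let $\Gamma=\{v\in\C^n:\Re v_n\ge|v|/\sqrt2\}$. If $z\in D$ is near $p$ and $v\in\Gamma$ is small, then
$z+v\in D$ and $h(z+v)\asymp h(z)+|v|$. Furthermore,
\begin{equation}\label{mon}
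|X|_{z+v}\lesssim|X|_z,\qquad K(z+v)\lesssim K(z),\qquad u(z+v)\le u(z)+C.
\end{equation}
Indeed, let $G$ be the intersection of $D$ with a small ball about $p$. Then $G+v\subset D$, so
$\kappa_D(z+v;X)\le\kappa_G(z;X)$ and $K(z+v)\le K_G(z)$. Near $p$ we have $\kappa_G\lesssim\kappa_D$, by
the Schwarz lemma and the boundedness of $D$. We also have $K_G\lesssim K$ near $p$, by the localization
theorem for the Bergman kernel of a pseudoconvex domain \cite{DFH}. This proves the first two
inequalities, and the third follows.

Set
\[
\mu_t(z)=u(z)-u(z+t\nu).
\]
By \eqref{mon}, the eigenvalues of $g(z+t\nu)$ with respect to $g(z)$ are bounded above, and an upper
bound for $\mu_t(z)$ gives a positive lower bound for their product. Consequently
\begin{equation}\label{rev}
\mu_t(z)\le A\quad\Longrightarrow\quad|X|_z\le C(A)\,|X|_{z+t\nu}.
\end{equation}

\begin{prop}\label{doubling}
\begin{enumerate}[(a)]
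\item For $z\in D$ near $p$ and small $t\ge0$,
\[
\mu_t(z)\le C\log(1+t/h(z))+C.
\]
\item For all $z,w\in D$,
\[
|\log\d_D(z)-\log\d_D(w)|\le C(1+d(z,w)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) By iteration and \eqref{mon}, it is enough to show that $\mu(z):=\mu_{h(z)}(z)$ is bounded above near
$p$. Suppose instead that $M_j:=\mu(q_j+t_j\nu)\to\infty$, where $\partial D\ni q_j\to p$ and $t_j\to0$.
Fix a small $t_0>0$, and replace $t_j$ by a point of $[t_j,t_0]$ at which $t\mapsto\mu(q_j+t\nu)$ is
maximal. We still have $M_j\to\infty$, and so $t_j\to0$, since $\mu$ is locally bounded in $D$. Put
\[
u_j(s)=\frac{u(q_j+t_js\nu)-u(q_j+t_j\nu)}{M_j},\qquad s\in\mathbb H:=\{\Re s>0\}.
\]
As $\partial D$ is $\mathcal C^1$-smooth, $h(q_j+t_js\nu)/t_j\to\Re s$ locally uniformly. So $u_j$ is
defined on any given compact subset of $\mathbb H$ for $j$ large, and $\Delta u_j\to0$ locally uniformly
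by \eqref{levi} and \eqref{triv}. Let $S=\{\sigma\in\C:|\Im\sigma|\le\Re\sigma\}$. By \eqref{mon} and the
choice of $t_j$, for $j$ large,
\begin{gather}
u_j(s+\sigma)\le u_j(s)+C/M_j\quad(\sigma\in S),\label{cone}\\
u_j(1)=0,\qquad u_j(2)=-1,\qquad u_j(2^k)\ge-k.\label{growth}
\end{gather}

These relations bound $u_j$ on compact subsets of $1+S$. The functions $u_j(s)-u_j(s+1)+C/M_j$ are
nonnegative, bounded at $s=1$, and their Laplacians tend to $0$. By Harnack's inequality they are locally
uniformly bounded on $\mathbb H$. Any compact subset of $\mathbb H$ has an integer translate in $1+S$, so
the $u_j$ are locally uniformly bounded on $\mathbb H$. A subsequence thus converges locally uniformly to
a harmonic function $u_\infty$, which satisfies \eqref{growth}.

The holomorphic function $F=-2\,\partial u_\infty/\partial s$ is not identically zero, and \eqref{cone}
gives $\Re F\ge|\Im F|$. Hence $\Re F^2\ge0$. If $F$ is not constant, Harnack's inequality on $\mathbb H$
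gives
\[
(\Re F(t))^2\ge\Re F^2(t)\ge\Re F^2(1)/t>0,\qquad t\ge1.
\]
Whether $F$ is constant or not, we get $-\partial_tu_\infty(t)=\Re F(t)\gtrsim t^{-1/2}$ for $t\ge1$.
This contradicts $u_\infty(2^k)\ge-k$.

(b) By \eqref{mon}, there is a constant $C_0$ such that $\mu_t+C_0\ge1$ near $p$ for all small $t$.
For $x$ near $p$, the function $(\mu_t+C_0)\circ\Psi_x$ has bounded Laplacian on a ball of fixed radius,
by \eqref{levi} and \eqref{mon}. Being at least $1$, it has gradient $O(\mu_t(x)+C_0)$ at the origin.
So $\log(\mu_t+C_0)$ has bounded gradient with respect to $g$ near $p$, uniformly in $t$.

Choose $\rho>0$ so small that $B(z,2\rho)$ stays in this region when $z$ is near $p$; this is possible by
\eqref{triv}. Let $t=h(z)$. By (a), $\mu_t$ is bounded on $B(z,2\rho)$, and \eqref{rev} gives
\begin{equation}\label{near}
|\nu|_x\lesssim|\nu|_{x+t\nu},\qquad x\in B(z,2\rho).
\end{equation}
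The segment from $z$ to $z-t\nu\in\partial D$ has infinite length, since $g$ is complete. Consider its
initial part of length $\rho$. For $x$ in that part, $x+t\nu\in z+[0,t]\nu$, so $|\nu|_x\lesssim|\nu|_z$
by \eqref{near} and \eqref{mon}. Integrating, we obtain $\rho\lesssim t|\nu|_z$. Thus
$|\nu|_z\gtrsim1/h(z)$ near $p$.

Reducing $\rho$ and the neighborhood, we deduce from this, \eqref{near} and \eqref{triv} that
\[
1/h(x)\lesssim|\nu|_x\lesssim|\nu|_{x+t\nu}\lesssim1/t=1/h(z),\qquad x\in B(z,2\rho).
\]
By the compactness of $\partial D$ and the completeness of $g$, there is therefore $\rho>0$ such that
$\d_D(x)\gtrsim\d_D(z)$ for all $x,z\in D$ with $d(x,z)\le\rho$. Subdividing a geodesic gives (b).
\end{proof}

In particular, $\d_D\asymp\d_D(z)$ on $\Psi_z(\B)$.

\subsection{A linear condition for negative pinching.}

Consider the operators $P=\sum_{1\le|\alpha|\le2}a_\alpha\partial^\alpha$ with constant coefficients,
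where only holomorphic derivatives occur, and let $|P|^2=\sum|a_\alpha|^2$. For a smooth real function
$\Phi$ near $0\in\C^n$, define the Hermitian form
\[
J\Phi(P)=\sum_{\alpha,\alpha'}a_\alpha\overline{a_{\alpha'}}\,
\partial^\alpha\bar\partial^{\alpha'}\Phi(0).
\]
It depends linearly on $\Phi$. If $f$ is holomorphic near $0$ and $f(0)=0$, the chain rule gives
\begin{equation}\label{natural}
J(\Phi\circ f)(P)=J\Phi(f_*P),
\end{equation}
where $f_*P$ is the operator of the same kind defined by $(f_*P)H(0)=P(H\circ f)(0)$ for holomorphic $H$.
If $f'(0)$ and $f''(0)$ are bounded, then $|f_*P|\lesssim|P|$. If $f'(0)^{-1}$ is bounded too, then
$|f_*P|\asymp|P|$.

When $\LL\Phi$ is positive definite at $0$, completing the square in $Z$ shows that \eqref{curv} can be
written as
\begin{equation}\label{schur}
-\mathcal R(X,\overline X,Y,\overline Y)=\min_{Z\in\C^n}J\Phi(\partial_X\partial_Y+\partial_Z).
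\end{equation}
Note that $|\partial_X\partial_Y|\asymp|X||Y|$ and $J\Phi(\partial_X)=\LL\Phi(0;X)$. Hence, to prove
Theorem \ref{crit}, it suffices to find $\Phi\in\mathcal C^\infty(D)$ such that
\begin{equation}\label{goal}
J(\Phi\circ\Psi_z)(P)\asymp|P|^2\quad\mbox{uniformly in }z\in D.
\end{equation}
Indeed, $\LL\Phi$ is then comparable to $g$, so it is complete, and it is negatively pinched by
\eqref{schur}.

Positivity will come from the following computation.

\begin{claim}\label{expo}
Let $\psi$ be a smooth real function whose derivatives of orders $1$ to $4$ at $0$ are bounded by $A$,
and let $\LL\psi(0;X)\ge|X|^2/A$. There are $c,k_0>0$, depending only on $A$ and $n$, such that
\[
J(e^{k\psi})(P)\ge c\,e^{k\psi(0)}|P|^2,\qquad k\ge k_0.
\]
\end{claim}

\begin{proof}
Write $\psi=\psi(0)+2\Re H+\psi_1$, where $H$ is a holomorphic polynomial of degree at most $2$,
$H(0)=0$, and $\partial^\alpha\psi_1(0)=0$ for $|\alpha|\le2$. Split $P=P_1+P_2$ into homogeneous parts.
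By the Leibniz rule, $P(e^{kH}F)(0)=QF(0)$ for every smooth $F$, where
\[
Q=q_0+Q_1+P_2,\qquad q_0\in\C,\qquad|Q_1-P_1|\lesssim k|P_2|,
\]
and $Q_1$ is homogeneous of order one. Therefore
$J(e^{k\psi})(P)=e^{k\psi(0)}Q\overline Q\,e^{k\psi_1}(0)$.

At the origin, the pure derivatives of $e^{k\psi_1}$ of orders $1$ and $2$ vanish, and
\begin{gather*}
(e^{k\psi_1})_{i\bar j}=k\psi_{i\bar j},\qquad(e^{k\psi_1})_{il\bar j}=O(k),\\
(e^{k\psi_1})_{il\bar j\bar r}=k^2(\psi_{i\bar j}\psi_{l\bar r}+\psi_{i\bar r}\psi_{l\bar j})+O(k).
\end{gather*}
So, for some $c_1>0$ and for $k$ large,
\begin{multline*}
Q\overline Q\,e^{k\psi_1}(0)\ge|q_0|^2+c_1k|Q_1|^2+c_1k^2|P_2|^2-Ck|Q_1||P_2|-Ck|P_2|^2\\
\gtrsim k|Q_1|^2+k^2|P_2|^2\gtrsim|P_1|^2+|P_2|^2,
\end{multline*}
with constants independent of $k$.
\end{proof}

\subsection{Construction of the potential.}
\label{potential}

From now until the end of this section we assume \eqref{contr}. We keep the notation of subsection
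\ref{lifts}. For $y\in D$ near $p$, small $s\ge0$ and $\lambda=1+s/h(y)$, we have
\begin{gather}
\LL u(y+s\nu;X)\le C_1\lambda^{-2\eps}\LL u(y;X),\label{hess}\\
\eps\log\lambda-C_1\le\mu_s(y)\le C_1\log\lambda+C_1,\label{twosided}
\end{gather}
for some constant $C_1$. The first line follows from \eqref{contr} and \eqref{levi}. The upper bound in
the second is Proposition \ref{doubling}(a). The lower bound holds because \eqref{contr} gives
$\det g(y+s\nu)\lesssim\lambda^{-2n\eps}\det g(y)$, while $K(y+s\nu)\lesssim K(y)$.

Choose successively $M_0\ge2$, $A$ and $M>2$ so that
\[
C_1M_0^{-2\eps}\le\tfrac12,\qquad A=C_1\log M_0+C_1+1,\qquad
\eps\log\tfrac{M+1}2\ge C_1+A+1.
\]
For small $t>0$ set $\psi_t=\mu_{(M-1)t}-A$ and
\[
\phi_t(z)=\psi_t(z+t\nu)=u(z+t\nu)-u(z+Mt\nu)-A.
\]

\begin{claim}\label{weights}
Let $z\in D$ be near $p$, let $t>0$ be small, and put $y=z+t\nu$. Then, with constants independent of
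$z$ and $t$:
\begin{enumerate}[(a)]
\item if $\phi_t(z)\ge-1$, then $h(z)\le Mt$ and $\LL\psi_t(y;X)\gtrsim|X|_y^2$;
\item if $h(z)\le t$, then $\phi_t(z)\ge1$;
\item $\psi_t\circ\Psi_y$ and its derivatives of any given order are bounded at $0$;
\item $\phi_t\circ\Psi_z=(\psi_t\circ\Psi_y)\circ f$ near $0$, where $f$ is holomorphic, $f(0)=0$, and the
derivatives of $f$ at $0$ of any given positive order are $O((1+t/h(z))^{-\eps})$. If $t\le2h(z)$, then
$f'(0)^{-1}$ is bounded.
\end{enumerate}
\end{claim}

\begin{proof}
We apply \eqref{hess} and \eqref{twosided} with $s=(M-1)t$, so that $\lambda=(h(z)+Mt)/(h(z)+t)$.

If $\phi_t(z)\ge-1$, then $\lambda\ge M_0\ge2$. This forces $h(z)\le Mt$, and \eqref{hess} gives
$\LL\psi_t(y;X)\ge\frac12\LL u(y;X)$. If $h(z)\le t$, then $\lambda\ge(M+1)/2$, and so $\phi_t(z)\ge1$.
This proves (a) and (b).

Restrict $\Psi_y$ to a ball of fixed radius whose image stays near $p$. On this ball,
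$h\circ\Psi_y\gtrsim h(y)\ge t$ by Proposition \ref{doubling}(b), so $\psi_t\circ\Psi_y$ is bounded by
\eqref{twosided}. By \eqref{mon}, Proposition \ref{charts}(c) applies to $\Psi_y+s\nu$. It follows that
the coefficients of $\LL(\psi_t\circ\Psi_y)$ have bounded derivatives of each order on a smaller fixed
ball. Interior estimates for the Laplacian give (c).

On a ball of fixed radius, $h\circ\Psi_z\asymp h(z)$, and so
$\|(\Psi_z+t\nu)'\|\lesssim(1+t/h(z))^{-\eps}$ by \eqref{contr}. Proposition \ref{charts}(c) gives
$\Psi_z+t\nu=\Psi_y\circ f$, and the Cauchy estimates bound the derivatives of $f$. If $t\le2h(z)$, then
$|X|_z\lesssim|X|_y$ by \eqref{twosided} and \eqref{rev}, so $f'(0)^{-1}$ is bounded.
\end{proof}

Fix a smooth function $\chi:\R\to[0,1]$ which vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$.
Let $t_j=2^{-j}$, and take $j_0$ so large that Claim \ref{weights} applies to $t=t_j$ for $j\ge j_0$.
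For a constant $k$ to be chosen, define near $p$
\[
\Phi_p=\sum_{j\ge j_0}\chi(\phi_{t_j})\,e^{k\phi_{t_j}}.
\]
By Claim \ref{weights}(a), only the terms with $t_j\ge h(z)/M$ contribute at $z$. So the sum is locally
finite in $D$, and $\Phi_p$ is smooth.

\begin{claim}\label{local}
If $k$ is large enough, then for $z\in D$ near $p$:
\begin{enumerate}[(a)]
\item $0\le\Phi_p(z)\lesssim\log(1/\d_D(z))$, and the derivatives of $\Phi_p\circ\Psi_z$ at $0$ of any
given positive order are bounded;
\item $J(\Phi_p\circ\Psi_z)(P)\asymp|P|^2$.
\end{enumerate}
\end{claim}

\begin{proof}
There are $O(\log(1/\d_D(z)))$ nonzero terms, and they are uniformly bounded. By Claim
\ref{weights}(c),(d), the derivatives of positive order of the $j$-th term, composed with $\Psi_z$, are
$O((1+t_j/h(z))^{-\eps})$ at $0$. The sum of these quantities over $t_j\ge h(z)/M$ is bounded. This gives
(a), and with it the upper bound in (b).

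For the lower bound we may assume $h(z)\le t_{j_0}$. Let $J_j(P)$ be the contribution of the $j$-th term.
In what follows, the constants do not depend on $k$.

If $\phi_{t_j}(z)\ge0$, then $\chi(\phi_{t_j})-1$ vanishes to infinite order at $z$. By Claim
\ref{weights}(a),(c), we can apply Claim \ref{expo} to $\psi_{t_j}\circ\Psi_y$, where $y=z+t_j\nu$.
Together with \eqref{natural}, this gives, for large $k$,
\[
J_j(P)\ge c\,e^{k\phi_{t_j}(z)}|f_*P|^2\ge0.
\]
For the index $j$ with $h(z)\le t_j<2h(z)$, we have $\phi_{t_j}(z)\ge1$ and $|f_*P|\asymp|P|$ by Claim
\ref{weights}(b),(d). Thus $J_j(P)\gtrsim e^k|P|^2$ for this index.

If $\phi_{t_j}(z)<-1$, then $J_j=0$. If $-1\le\phi_{t_j}(z)<0$, then $|J_j(P)|\lesssim k^4|P|^2$. In the
latter case $h(z)/M\le t_j<h(z)$ by Claim \ref{weights}(a),(b), so there are at most $1+\log_2M$ such
indices. Altogether,
\[
J(\Phi_p\circ\Psi_z)(P)\ge(c'e^k-C'k^4)|P|^2
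\]
with $c'>0$, and it remains to take $k$ large.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{crit}.}
Cover $\partial D$ by finitely many neighborhoods $V_i$ of points $p_i$ in which Claim \ref{local} and
\eqref{contr} hold, the latter with a common $\eps$. Choose nonnegative
$\chi_i\in\mathcal C_c^\infty(V_i)$ with $\sum\chi_i=1$ near $\partial D$, and put
\[
\Phi_0=\sum_i\chi_i\Phi_{p_i}\in\mathcal C^\infty(D).
\]

Taking $t=t_0$ in \eqref{contr} and using \eqref{triv}, we get $|X|\lesssim\d_D(z)^\eps|X|_z$ on $D$.
Hence the Euclidean norm of $\Psi_z'$ is $O(\d_D(z)^\eps)$ on $\B$. The derivatives of positive order of
$\chi_i\circ\Psi_z$ at $0$ are then $O(\d_D(z)^\eps)$ as well. By the Leibniz rule and Claim
\ref{local}(a), for $z$ near $\partial D$,
\[
J(\Phi_0\circ\Psi_z)(P)=\sum_i\chi_i(z)J(\Phi_{p_i}\circ\Psi_z)(P)
+O\Bigl(\d_D(z)^\eps\log\frac1{\d_D(z)}\Bigr)|P|^2.
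\]
So $\Phi_0$ satisfies \eqref{goal} outside a compact set $E\subset D$. For $z\in E$ we have
$|J(\Phi_0\circ\Psi_z)(P)|\lesssim|P|^2$.

Finally, we correct the potential on $E$, in the spirit of \cite{Bak}. The form
$J(e^{|\Psi_z|^2})(P)$ is $O(|P|^2)$ for all $z$, because $D$ is bounded. It is nonnegative, because
$e^{|z|^2}=\sum|z^\alpha|^2/\alpha!$. For $z\in E$ it is $\gtrsim|P|^2$, by Claim \ref{expo} or directly
from this series, since $\Psi_z'(0)^{-1}$ is then bounded. Therefore
\[
\Phi=\Phi_0+N'e^{|z|^2}
\]
satisfies \eqref{goal} if the constant $N'$ is large enough.\qed

\section{Proof of Theorem \ref{gromov}}
\label{pfgromov}

We have to prove \eqref{contr}, and we may use the results of Section \ref{pfcrit} up to Proposition
\ref{doubling}. Since $d\asymp k_D$, the geodesic space $(D,d)$ is Gromov hyperbolic.

For $x\in D$ close to $\partial D$, choose a nearest boundary point $\pi(x)$. As in \cite{NT}, consider
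the lifts
\[
x^t=x+tn_{\pi(x)},\qquad0\le t\le t_0,
\]
where $t_0$ is small and fixed. Suppose that $x$ is near $p$, and let $\nu=n_p$. Both $n_{\pi(x)}$ and
$\nu$ are close to each other and lie in the cone $\Gamma$. So $\d_D\asymp\d_D(x)+t$ on the segment
$[x^t,x+t\nu]$, and \eqref{triv} gives
\begin{equation}\label{twolifts}
d(x^t,x+t\nu)\le C_2.
\end{equation}
By \eqref{mon}, the translation by $t\nu$ increases lengths near $p$ by a bounded factor at most.
Covering $\partial D$ by finitely many such neighborhoods, we find $\rho>0$ such that
$d(x^t,z^t)\lesssim1$ whenever $z$ is close to $\partial D$ and $d(x,z)\le\rho$. Subdividing a geodesic,
we obtain
\begin{equation}\label{fellow}
d(x^t,z^t)\le C(1+R)\quad\mbox{if }d(x,z)\le R,
\end{equation}
provided that $\d_D(z)$ is small in terms of $R$. Here Proposition \ref{doubling}(b) keeps the geodesic
close to $\partial D$.

Hyperbolicity removes the dependence on $R$ in \eqref{fellow}, once the lifts are high enough.

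\begin{claim}\label{funnel}
There is $R_0>0$ with the following property. For every $R>0$ there are $M>1$ and $\eta>0$ such that
\[
d(x^t,z^t)<R_0\quad\mbox{if }\d_D(z)<\eta,\ x\in B(z,R),\ t=M\d_D(z).
\]
\end{claim}

\begin{proof}
By Proposition \ref{doubling}(b), $\d_D(x)\le A\d_D(z)$ for some $A=A(R)\ge1$. Let $\Lambda$ be large, and
put
\[
t(\tau)=Ae^\tau\d_D(z),\qquad\sigma_1(\tau)=z^{t(\tau)},\qquad\sigma_2(\tau)=x^{t(\tau)},
\qquad0\le\tau\le2\Lambda.
\]
We choose $\eta$ after $\Lambda$, so small that $t(2\Lambda)\le t_0$ and \eqref{fellow} applies.

We have $\d_D(\sigma_i(\tau))\asymp t(\tau)$ with constants independent of $R$. So the curves $\sigma_i$
have bounded speed by \eqref{triv}, and they are quasi-geodesics by Proposition \ref{doubling}(b), again
with constants independent of $R$. Join their initial points, and also their end points, by geodesics.
These two geodesics have length at most $C(1+R)$, by \eqref{fellow}.

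By the Morse lemma and the thinness of quadrilaterals, $\sigma_1(\Lambda)$ lies within a distance $C_3$,
independent of $R$, of $\sigma_2$ or of one of the two geodesics. The geodesics are excluded if $\Lambda$
is large in terms of $R$. Hence $d(\sigma_1(\Lambda),\sigma_2(\tau))\le C_3$ for some $\tau$. Proposition
\ref{doubling}(b) then gives $|\tau-\Lambda|\lesssim1$. So $d(\sigma_1(\Lambda),\sigma_2(\Lambda))$ is
bounded independently of $R$, and we take $M=Ae^\Lambda$.
\end{proof}

We also need a Schwarz lemma for balls. If $x\in B(z,R)$, then $\Psi_x$ maps a ball of fixed radius into
$B(z,R+1)$, so that $\kappa_{B(z,R+1)}(x;X)\lesssim|X|_x$. Integrating along geodesics from $z$, we find
$\theta_R\in(0,1)$, independent of $z$, such that
\begin{equation}\label{schwarz}
\sup_{B(z,R)}|F|\le\theta_R\sup_{B(z,R+1)}|F|
\end{equation}
for every holomorphic function $F$ on $B(z,R+1)$ with $F(z)=0$.

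\begin{claim}\label{shrink}
For each $R$, the Euclidean diameter of $B(z,R)$ tends to $0$ as $z\to\partial D$.
\end{claim}

\begin{proof}
Let
\[
e(R)=\limsup_{z\to\partial D}\ \sup_{x\in B(z,R)}|x-z|<\infty.
\]
With $t=M\d_D(z)$ as in Claim \ref{funnel}, we have $|x-z|\le|x^t-z^t|+2t$, $x^t\in B(z^t,R_0)$, and
$z^t\to\partial D$ as $z\to\partial D$. Hence $e(R)\le e(R_0)$ for every $R$. Applying \eqref{schwarz} to
linear functionals of $x-z$ of norm one, we get
\[
e(R_0)\le\theta_{R_0}\,e(R_0+1)\le\theta_{R_0}\,e(R_0).
\]
So $e(R_0)=0$, and therefore $e(R)=0$ for all $R$.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{gromov}.}
Fix $p\in\partial D$, and use the notation of subsection \ref{lifts}. Let $R_1=R_0+2C_2$, $R=R_1+1$ and
$\theta=\theta_{R_1}$. Let $M$ correspond to $R$ in Claim \ref{funnel}. Put
\[
c(z;X)=\gamma_{B(z,R)}(z;X).
\]
Since $\gamma_D(z;X)\le c(z;X)\le\kappa_{B(z,R)}(z;X)\lesssim|X|_z$, our hypothesis gives
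$c(z;X)\asymp|X|_z$.

Let $z$ be close enough to $p$, and let $t=M\d_D(z)$. By Claim \ref{shrink}, \eqref{twolifts} applies to
every point of $B(z,R)$. So, by Claim \ref{funnel}, the translation by $t\nu$ maps $B(z,R)$ into
$B(z+t\nu,R_1)$. Suppose that $F:B(z+t\nu,R)\to\D$ is holomorphic and vanishes at $z+t\nu$. By
\eqref{schwarz}, the function $x\mapsto F(x+t\nu)/\theta$ is a competitor for $c(z;X)$. Thus
\[
c(z+M\d_D(z)\nu;X)\le\theta\,c(z;X).
\]

We iterate this inequality along the points $z_0=z$, $z_{j+1}=z_j+M\d_D(z_j)\nu$. As long as they remain
near $p$, the ratios $h(z_{j+1})/h(z_j)$ lie between two constants $C_4,C_5$ with $1<C_4\le C_5$.
Given a small $t\ge0$, let $j$ be the last index with $h(z_j)\le h(z)+t$. Then
$C_5^{j+1}\ge1+t/h(z)$, and by \eqref{mon},
\[
|X|_{z+t\nu}\lesssim|X|_{z_j}\lesssim\theta^j|X|_z\lesssim(1+t/h(z))^{-\eps}|X|_z,
\qquad\eps=\frac{\log(1/\theta)}{\log C_5}.
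\]
This is \eqref{contr}, and Theorem \ref{crit} completes the proof.\qed

\section{Refinements of Theorems \ref{main} and \ref{crit}}

The metric that we have constructed has stronger properties than those stated.

\begin{prop}
The function $\Phi$ in Theorem \ref{crit} can be chosen so that the following hold, all norms being
taken with respect to $\LL\Phi$:
\begin{enumerate}[(a)]
\item $-\sum\mathcal R_{i\bar jk\bar l}T^{ik}\overline{T^{jl}}\asymp\|T\|^2$ for all symmetric tensors $T$;
\item $\partial\Phi$ is bounded, and so is each covariant derivative of $\mathcal R$.
\end{enumerate}
\end{prop}

\begin{proof}
Formula \eqref{schur} remains valid when $\partial_X\partial_Y$ is replaced by
$\sum T^{ik}\partial_i\partial_k$, so (a) follows from \eqref{goal}. Claim \ref{local}(a) and the gluing
argument show that the derivatives of $\Phi\circ\Psi_z$ at $0$ of any given positive order are bounded
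uniformly in $z$. This gives (b).
\end{proof}

Finally, the bound on the corank in Theorem \ref{main} cannot be raised. The domain below is of the kind
introduced by Herbort \cite{He}, and the use of Proposition \ref{wy}(b) as an obstruction is taken from
\cite{WY,BG}.

\begin{prop}\label{corank}
For $n\ge3$, the domain
\[
D=\{z\in\C^n:|z_1|^6+|z_1z_2|^2+|z_2|^6+|z_3|^2+\dots+|z_n|^2<1\}
\]
is pseudoconvex, of finite type and of Levi corank at most two. No complete K\"ahler metric on $D$ is
negatively pinched near $\partial D$.
\end{prop}

\begin{proof}
The boundary is real-analytic and compact, hence of finite type. The defining function is
plurisubharmonic, and strongly so in the variables $z_3,\dots,z_n$.

Let $e_1,\dots,e_n$ be the standard basis, and let $z=(1-\eta)e_3$ with $0<\eta<1$. Affine discs show
that $\kappa_D(z;e_j)\le\eta^{-1/6}$ for $j=1,2$. The holomorphic function $F=z_1z_2(1-z_3)^{-1/2}$
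satisfies $|F|^2\le2$ on $D$. If $f\in\mathcal O(\D,D)$, $f(0)=z$ and $f'(0)=a(e_1+e_2)$, then
\[
F(f(\zeta))=a^2\eta^{-1/2}\zeta^2+O(\zeta^3),
\]
so $|a|^2\le\sqrt{2\eta}$. Thus $\kappa_D(z;e_1+e_2)\ge(2\eta)^{-1/4}$.

Letting $\eta\to0$, we see that $\kappa_D$ is not comparable to any Hermitian norm. By Proposition
\ref{wy}(b), $D$ has no complete, negatively pinched K\"ahler metric. By \cite{Bak}, it has none that is
negatively pinched near $\partial D$ either.
\end{proof}

Hence the existence part of the conjecture in \cite{BGZ} holds in dimension two and fails in every
higher dimension. Our construction gives no information on the sign of the Riemannian sectional
curvature.

\begin{thebibliography}{99}

\bibitem{Bak} O. Bakkacha, {\it Negative holomorphic bisectional curvature of some bounded domains},
arXiv:2407.10295.

\bibitem{BB} Z.M. Balogh, M. Bonk, {\it Gromov hyperbolicity and the Kobayashi metric on strictly
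pseudoconvex domains}, Comment. Math. Helv. 75 (2000), 504--533.

\bibitem{Bl} J.S. Bland, {\it The Einstein--K\"ahler metric on $\{|z|^2+|w|^{2p}<1\}$},
Michigan Math. J. 33 (1986), 209--220.

\bibitem{BG} F. Bracci, H. Gaussier, {\it Abstract boundaries and continuous extension of
biholomorphisms}, arXiv:2205.09998.

\bibitem{BGZ} F. Bracci, H. Gaussier, A. Zimmer, {\it The geometry of domains with negatively pinched
K\"ahler metrics}, J. Differential Geom. 126 (2024), 909--938.

\bibitem{BH} M.R. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BrG} K. Broder, H. Gaussier, {\it Curvature of hyperbolic complex manifolds}, arXiv:2606.05452.

\bibitem{Cal} E. Calabi, {\it Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953), 1--23.

\bibitem{Ca1} D. Catlin, {\it Subelliptic estimates for the $\bar\partial$-Neumann problem on
pseudoconvex domains}, Ann. of Math. 126 (1987), 131--191.

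\bibitem{Ca2} D. Catlin, {\it Estimates of invariant metrics on pseudoconvex domains of dimension two},
Math. Z. 200 (1989), 429--466.

\bibitem{Cho} S. Cho, {\it Estimates of invariant metrics on some pseudoconvex domains in $\C^n$},
J. Korean Math. Soc. 32 (1995), 661--678.

\bibitem{DFH} K. Diederich, J.E. Forn\ae ss, G. Herbort, {\it Boundary behavior of the Bergman metric},
Proc. Sympos. Pure Math. 41 (1984), 59--67.

\bibitem{EH} C.J. Earle, R.S. Hamilton, {\it A fixed point theorem for holomorphic mappings},
Proc. Sympos. Pure Math. 16 (1970), 61--65.

\bibitem{Fi} M. Fiacchi, {\it Gromov hyperbolicity of pseudoconvex finite type domains in $\C^2$},
Math. Ann. 382 (2022), 37--68.

\bibitem{Fu} S. Fu, {\it Geometry of Reinhardt domains of finite type in $\C^2$},
J. Geom. Anal. 6 (1996), 407--431.

\bibitem{He} G. Herbort, {\it Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains
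in $\C^3$ of finite type}, Manuscripta Math. 45 (1983), 69--76.

\bibitem{KY} K.-T. Kim, J. Yu, {\it Boundary behavior of the Bergman curvature in strictly pseudoconvex
polyhedral domains}, Pacific J. Math. 176 (1996), 141--163.

\bibitem{Kl} P.F. Klembeck, {\it K\"ahler metrics of negative curvature, the Bergmann metric near the
boundary, and the Kobayashi metric on smooth bounded strictly pseudoconvex sets},
Indiana Univ. Math. J. 27 (1978), 275--282.

\bibitem{Ko} S. Kobayashi, {\it Geometry of bounded domains}, Trans. Amer. Math. Soc. 92 (1959), 267--290.

\bibitem{NPZ} N. Nikolov, P. Pflug, W. Zwonek, {\it Estimates for invariant metrics on $\C$-convex
domains}, Trans. Amer. Math. Soc. 363 (2011), 6245--6256.

\bibitem{NT} N. Nikolov, P.J. Thomas, {\it Optimal bounds for the Kobayashi distance near
$\mathcal C^2$-smooth boundary points}, arXiv preprint, June 2025.

\bibitem{Oh} T. Ohsawa, {\it A remark on the completeness of the Bergman metric},
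Proc. Japan Acad. Ser. A Math. Sci. 57 (1981), 238--240.

\bibitem{Shi} W.-X. Shi, {\it Ricci flow and the uniformization on complete noncompact K\"ahler
manifolds}, J. Differential Geom. 45 (1997), 94--220.

\bibitem{WY} D. Wu, S.-T. Yau, {\it Invariant metrics on negatively pinched complete K\"ahler manifolds},
J. Amer. Math. Soc. 33 (2020), 103--133.

\bibitem{Ya} P. Yang, {\it On K\"ahler manifolds with negative holomorphic bisectional curvature},
Duke Math. J. 43 (1976), 871--874.

\bibitem{Ye} S.-K. Yeung, {\it Geometry of domains with the uniform squeezing property},
Adv. Math. 221 (2009), 547--569.

\bibitem{Z1} A. Zimmer, {\it Compactness of the $\bar\partial$-Neumann problem on domains with bounded
intrinsic geometry}, J. Funct. Anal. 281 (2021), 108992.

\bibitem{Z2} A. Zimmer, {\it Subelliptic estimates from Gromov hyperbolicity},
Adv. Math. 402 (2022), 108334.

\end{thebibliography}
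\end{document}
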